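\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\UH{\mathbb{H}}
\def\H{\mathcal{H}}
\def\K{\mathcal{K}}
\def\G{\mathcal{G}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{Main}{Main Result}

\begin{document}

\title{Selection of the Crack Path in Quasi-Static Antiplane Fracture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K(t)$ be any limit of the time-discrete minimization scheme for antiplane brittle
fracture with connected cracks. We prove that, while the length of $K(t)$ is continuous,
the new crack in the interior consists of $C^{1,1/2}$ arcs, and that every new point is
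created with
$$
u=\textrm{const}\pm\sqrt{2/\pi}\,r^{1/2}\sin(\theta/2)+o(r).
$$
The absence of a term of order $r$ is the principle of local symmetry. It gives a
Loewner equation for the crack path.

This law is not a consequence of stability and energy balance. We exhibit one load with a
continuum of quasi-static evolutions along different paths, of which only one is a limit
of the scheme.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

In antiplane shear, the theory of brittle fracture of Gilles Francfort and Jean-Jacques
Marigo \cite{FM} rests on the functional
$$
J(g,K)=E(g,K)+\H^1(K),
$$
$$
E(g,K)=\min\Big\{\int_{\Omega\setminus K}|\nabla u|^2;\ u=g\textrm{ on }
\partial\Omega\setminus K\Big\},
$$
that is, on the Mumford-Shah functional without fidelity term. Griffith's classical
criterion says when a crack advances along a known path. The attraction of the variational
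theory is that the path should come out of the minimization. We ask which path that is.

The answer has two parts. The usual definition of a quasi-static evolution does not
determine the path, even for a straight crack under a symmetric load. The time-discrete
scheme by which evolutions are constructed contains more information than that definition.
Its limits obey a differential equation for the path whenever they grow continuously.

We first fix the model, then review earlier work, and then state the results.

\subsection{Problem Setting.}

Let $\Omega\subset\C$ be a bounded, simply connected Lipschitz domain. The initial crack
$K_0\subset\overline\Omega$ is a continuum of finite, positive length, and $\K$ is the
class of all continua $K$ of finite length with $K_0\subset K\subset\overline\Omega$. The
load $t\mapsto g(t)$ is absolutely continuous from $[0,T]$ to $H^1(\Omega\setminus K_0)$.
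A crack $K\in\K$ is {\sl stable} for $g$ if $J(g,K)\le J(g,K')$ for all $K'\in\K$
containing $K$. We assume that $K_0$ is stable for $g(0)$.

\begin{definition}\label{DefQS}
An increasing family $K(t)\in\K$ with $K(0)=K_0$ is a quasi-static evolution if $K(t)$ is
stable for $g(t)$ for every $t$, and the corresponding displacements $u(t)$ satisfy
\begin{equation}\label{Balance}
J(g(t),K(t))=J(g(0),K_0)+2\int_0^t\!\!\int_\Omega\nabla u(s)\cdot\nabla\dot g(s)\,dx\,ds .
\end{equation}
It is progressive on $[a,b]$ if $\H^1(K(t))$ is continuous on $[a,b]$.
\end{definition}

Given a time step $\delta$, let $K^\delta_0=K_0$ and let $K_j^\delta$ be any solution of
\begin{equation}\label{Scheme}
\min\{J(g(j\delta),K);\ K\in\K,\ K\supset K^\delta_{j-1}\}.
\end{equation}
Put $K^\delta(t)=K_j^\delta$ for $j\delta\le t<(j+1)\delta$.

\begin{definition}
We call $K(t)$ a limit evolution if, for some $\delta_n\to0$, the sets
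$K^n(t):=K^{\delta_n}(t)$ converge to $K(t)$ in the Hausdorff metric for every $t$.
\end{definition}

No regularity of the cracks is assumed, and there may be any number of tips.

\subsection{Background.}

The existence theory for this model is due to Gianni Dal Maso and Rodica Toader.

\begin{thm}[\cite{DT}]\label{DTthm}
Every sequence of discrete solutions with $\delta_n\to0$ has a subsequence converging to a
limit evolution. Every limit evolution is a quasi-static evolution. The discrete solutions
satisfy (\ref{Balance}) with ``$\le$'', up to an error that tends to zero.
\end{thm}

{\bf Remark:} {\sl In \cite{DT} the load lies in $H^1(\Omega)$. It enters the proof only
through the continuity property (\ref{Cont}) below and the quadratic dependence of $E$ on
$g$, so a jump across $K_0$ changes nothing. We allow such a jump for the sake of Section
\ref{SecEx}.}

\vspace{1mm}

Theorem \ref{DTthm}, (\ref{Cont}) and the Go\l ab semicontinuity theorem give
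\begin{equation}\label{Length}
\H^1(K^n(t))\to\H^1(K(t))\quad\textrm{for every }t.
\end{equation}
In \cite{DT} Griffith's criterion is derived under the assumption that the tips move along
regular arcs. Existence without topological restrictions was proved in \cite{FL}. Neither
paper identifies the path.

Away from the old crack, each step (\ref{Scheme}) is a Mumford-Shah problem. The interior
structure of its minimizers is now known, since the Mumford-Shah conjecture has been proved
\cite{Dea}, \cite{OA}. John Andersson and Hayk Mikayelyan \cite{AM} showed that the
curvature of a minimizer vanishes at a crack-tip; see also \cite{DFG}. They proposed to use
variations of the tip across the crack to study quasi-static growth, and that proposal is
our starting point. The static theory alone does not settle the matter. It applies in balls
no larger than the latest increment of the crack, and these disappear as $\delta\to0$.

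At the tip of a smooth crack, with $\theta$ measured from the forward tangent,
$$
u=\textrm{const}+k_1r^{1/2}\sin(\theta/2)+k_2\,r\cos\theta+o(r).
$$
Griffith's criterion is $k_1^2=2/\pi$. The {\sl principle of local symmetry}, which goes
back to Barenblatt and Cherepanov \cite{BC}, is the postulate that a crack grows with
$k_2=0$. The principle of the same name in plane elasticity \cite{GS} concerns the leading
coefficient, so it can be tested against stability at first order \cite{CFM}. The antiplane
principle is of a different nature. Bending an extension of length $\ell$ gains only an
energy of order $k_2^2\ell^2$, which the stiffness of the body can outweigh.

The closest earlier work is by Gerardo Oleaga \cite{O1}, \cite{O2}. He wrote the released
energy as a functional of univalent functions, and obtained $k_2=0$ by imposing a stability
condition on trial paths generated by the Loewner equation. For slits growing in a harmonic
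field, local symmetry is known to correspond to the geodesic growth of Carleson and Makarov
\cite{CM}; see \cite{Co}, \cite{Dev}. We know of no derivation of the law from
(\ref{Scheme}).

\subsection{Main Results.}

Let $t(z)$ denote the first time at which $z\in K(t)$.

\begin{Main}{\sc [See Theorem \ref{ThmSym}.]}
Let $K(t)$ be a limit evolution that is progressive on $[a,b]$, and let
$z\in\Omega\cap K(b)\setminus K(a)$. Near $z$ the set $K(b)$ is a simple $C^{1,1/2}$ arc,
possibly ending at $z$, along which $t(\cdot)$ is strictly increasing. At time $t(z)$, in
polar coordinates at $z$ with $\theta$ measured from the forward tangent,
\begin{equation}\label{Sym}
u=\textrm{const}\pm\sqrt{\frac2\pi}\,r^{1/2}\sin(\theta/2)+o(r),
\end{equation}
uniformly in every sector $|\theta|\le\pi-\epsilon$.
\end{Main}

To turn this into an equation, describe a new arc by a Loewner chain $Z_c$ with driving
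function $\lambda(c)$; see Section \ref{SecNot}. Let $F_c$ be holomorphic with
$\re F_c=u\circ Z_c$, where $u$ is taken at the time when the tip reaches $Z_c(\lambda(c))$.

\begin{Main}{\sc [See Theorem \ref{ThmODE} and Corollary \ref{CorUniq}.]}
Under the same assumptions $\lambda$ is locally Lipschitz and
\begin{equation}\label{ODE}
\dot\lambda(c)=3\,\frac{F_c''(\lambda(c))}{F_c'(\lambda(c))}\quad\textrm{for a.e. }c.
\end{equation}
For a single tip under proportional loading this determines the path uniquely.
\end{Main}

\begin{Main}{\sc [See Theorem \ref{ThmEx}.]}
Let $\Omega=B_1(0)$, $K_0=[-1,0]$ and $g(t)=\sqrt{2/\pi}\,\im\sqrt{z-t}$ on
$\partial\Omega$. The only limit evolution is $K(t)=[-1,t]$. For small $T$ there is
nevertheless a continuum of progressive quasi-static evolutions, no two of which follow the
same path.
\end{Main}

The scope of the first two results should be kept in mind. They concern connected cracks
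and interior points. They do not describe the crack created in a jump of the evolution, and
we do not give conditions that exclude jumps.

The difficulty is that $k_2$ is not continuous under the estimates available. A kink of
angle $\sqrt\ell$ at distance $\ell$ behind the tip changes $k_2$ by an amount of order
one. So we do not try to pass to the limit in an Euler-Lagrange condition. We follow a
geometric quantity $p$, the length that has to be spent per unit of conformal capacity at
the tip. By Bieberbach's inequality $p$ decreases when a crack is continued along a
hyperbolic geodesic.

Stability and this monotonicity give uniform estimates at the tips, and they make $p$ pass
to the limit (Sections \ref{SecChart} and \ref{SecConv}). In Section \ref{SecVar} we vary
the toughness of the material within one time step, and show that the minimizer lowers $p$
at least as fast as the bound for geodesic continuation predicts. In Section \ref{SecSym}
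we factor out the old crack. What remains of $p$ starts at its least possible value, and it
is essentially nonincreasing. Hence it stays minimal, and this forces the path to be
geodesic. The function theory is collected in the Appendix.

\subsection{Notation and Conventions.}\label{SecNot}

We write $B_r(z)$ for discs in the physical plane, $\UH$ for the upper half-plane,
$D_R=\{|w|<R\}$ and $D_R^+=D_R\cap\UH$. When the load is fixed we write $E(K)$.

Continua of finite length are locally connected and arcwise connected. If $K^-\subset K$
belong to $\K$, each component of $K\setminus K^-$ is open in $K$ and has a limit point in
$K^-$. Deleting any family of these components leaves an element of $\K$.

A {\sl hull} is a bounded, relatively closed $A\subset\UH$ such that $\UH\setminus A$ is
simply connected. We let $f_A:\UH\to\UH\setminus A$ be the conformal map with
$f_A(w)=w-2c/w+\dots$ at infinity, and call $c$ the {\sl capacity} of $A$. If
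$A\subset D_\epsilon$, then by \cite[Section 3.4]{L} we have $c\le\epsilon^2$,
$|f_A(w)-w|\le\min(3\epsilon,2c/\im w)$ and
\begin{equation}\label{Hull}
f_A^{-1}(w)=w+\frac{2c}{w}+O\Big(\frac{c\epsilon}{|w|^2}\Big)\quad\textrm{for }
|w|\ge2\epsilon .
\end{equation}
A {\sl Loewner chain} for a simple arc $\gamma$ is a family of univalent maps $Z_c$ on $\UH$
with $Z_{c'}=Z_c\circ f_{c,c'}$ for $c<c'$. Here $f_{c,c'}=f_A$ for the slit
$A=Z_c^{-1}(\gamma(c,c'])$, and $\gamma$ is parametrized so that $A$ has capacity $c'-c$.
The {\sl driving function} $\lambda(c)\in\R$ is the preimage of the tip $\gamma(c)$. It is
continuous, and $\partial_{c'}f_{c,c'}^{-1}=2/(f^{-1}_{c,c'}-\lambda(c'))$; see
\cite[Section 4.1]{L}.

For a univalent $Z:\UH\to\C$ and $x\in\R$ we put
$$
h(w)=\log\frac{|Z'(w)|}{\im w},\qquad p(x)=\lim_{y\to0^+}e^{h(x+iy)},\qquad
\Lambda(w)=\log\frac{Z'(w)}{w-x}.
$$
The limit exists in $(0,\infty]$ by Lemma \ref{LemKoebe}. We say that $(Z,x)$ is
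{\sl $M$-regular} if $p(x)<\infty$ and $\log p(x)-h(x+iy)\le My^2$ for all $y>0$. Indices on
$Z$ are inherited by the objects derived from it.

\section{Preliminary Estimates.}

The arguments in this section are variants of known ones; compare \cite{B}, \cite{CL} and
\cite{CLLS}.

Let $V_K$ be the space of $\eta\in H^1(\Omega)$ that vanish quasi-everywhere on $K$, with
norm $\|\nabla\eta\|_{L^2}$. Smooth functions vanishing near $K$ are dense in $V_K$. By
\cite{DT} the displacement has a harmonic conjugate $\psi\in V_K$, so that
$\nabla\psi=\nabla^\perp u$ and $E=\int|\nabla\psi|^2$. An integration by parts gives
\begin{equation}\label{Dual}
\int\nabla\psi\cdot\nabla\eta=\int\nabla^\perp g\cdot\nabla\eta\quad
\textrm{for all }\eta\in V_K,
\end{equation}
and the right side is zero if $\eta$ has compact support in $\Omega$. By \v Sver\'ak's
theorem \cite{S}, Hausdorff convergence of continua implies Mosco convergence of the spaces
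$V_K$. Therefore
\begin{equation}\label{Cont}
g_n\to g,\ K_n\to K\quad\Longrightarrow\quad\psi_n\to\psi\textrm{ in }H^1(\Omega).
\end{equation}

If $K_1\subset K_2$ then $\psi_2$ is the orthogonal projection of $\psi_1$ onto $V_{K_2}$.
Let $\chi$ be a cut-off function with compact support in $\Omega$ and $\chi=1$ on
$K_2\setminus K_1$. Then $\psi_1-\psi_2$ is orthogonal to $(1-\chi)\psi_1$, and $\psi_1$ is
orthogonal to $\chi\psi_1$ and to $\chi\psi_2$. Hence
\begin{equation}\label{Recip}
E(K_1)-E(K_2)=\int|\nabla(\psi_1-\psi_2)|^2
=\int(\psi_2\nabla\psi_1-\psi_1\nabla\psi_2)\cdot\nabla\chi .
\end{equation}

For $z\in K\cap\Omega$ and
$r<\min(\textrm{dist}(z,\partial\Omega),\frac12\textrm{diam}\,K_0)$ we put
$$
\Phi(z,r)=\frac1r\int_{B_r(z)}|\nabla\psi|^2,\qquad G(z)=\lim_{r\to0}\Phi(z,r).
$$
We call $z$ {\sl critical} if $G(z)\ge1$.

\begin{lem}\label{LemMon}
The function $\Phi(z,\cdot)$ is nondecreasing. In particular $G$ is upper semicontinuous in
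$(g,K,z)$. On compact subsets of $\Omega$ we have $\int_{B_r}|\nabla\psi|^2\le CEr$ and
$[\psi]^2_{C^{1/2}}\le CE$.

Suppose that $z_n\in K_n$ and $\Phi_n(z_n,sr_n)\to G$ for all $0<s<R\le\infty$. Then a
subsequence of $r_n^{-1/2}\psi_n(z_n+r_nz)$ converges, locally uniformly and in
$H^1_{loc}(B_R(0))$, to
$$
\pm\sqrt{2G/\pi}\,\re\sqrt{\bar\tau z},\qquad|\tau|=1 .
$$
If $G>0$, the rescaled cracks converge to the ray $-\tau\R_+$.
\end{lem}
\textsl{Proof:} By (\ref{Dual}), $\int_{B_r}|\nabla\psi|^2=\int_{\partial B_r}\psi\psi_r$
for a.e. $r$. The circle meets $K$, so Wirtinger's inequality gives
$\int_{\partial B_r}\psi^2\le4\int_{\partial B_r}\psi_\theta^2$. Thus
\begin{equation}\label{Mon}
\partial_r\Phi\ge\frac1r\int_{\partial B_r}\Big(\psi_r-\frac{\psi}{2r}\Big)^2 .
\end{equation}
The growth bound follows for balls that meet $K$, and for other balls by subharmonicity of
$|\nabla\psi|^2$. Morrey's lemma gives the H\"older bound.

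The rescaled functions therefore have a locally uniform limit $\psi_\infty$. It vanishes on
the limit crack, which meets every circle about the origin, and it is harmonic elsewhere.
The identity $\Delta\psi^2=2|\nabla\psi|^2$ holds along the sequence and in the limit, so
the gradients converge strongly. By (\ref{Mon}), $\psi_\infty=r^{1/2}\varphi(\theta)$. We
have $\varphi''+\varphi/4=0$ where $\varphi\ne0$, and $\varphi$ has a zero. Hence
$\varphi$ is a multiple of $|\cos((\theta-\theta_0)/2)|$, and the energy determines the
factor. \qed

\vspace{2mm}

We call $z\in K$ {\sl flat below $\rho$} if for each $r\le\rho$ the set $K\cap B_r(z)$ lies
within distance $r/100$ of a ray $z-\tau_r\R_+$. By Lemma \ref{LemMon} there is an
$\epsilon_0>0$ such that
\begin{equation}\label{Flat}
\textrm{a critical point with }\Phi(z,2\rho)<1+\epsilon_0\textrm{ is flat below }\rho.
\end{equation}

\begin{lem}\label{LemTip}
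\begin{enumerate}
\item If $K$ is stable then $G\le1$ on $K\cap\Omega$.
\item Let $\mu>0$ and let $K$ minimize $E+\mu\H^1$ among the cracks between $K^-\in\K$ and
$K$. Then every component $\Gamma\subset\Omega$ of $K\setminus K^-$ contains a point with
$G\ge\mu$.
\end{enumerate}
\end{lem}
\textsl{Proof:} Fix $z\in K\cap\Omega$ and a sequence $r\to0$ along which Lemma
\ref{LemMon} applies, say with $\tau=1$. Let $K_r\in\K$ contain $K$ or be contained in $K$,
and agree with $K$ outside $\overline{B_r(z)}$. Let $\psi^r$ be the corresponding function.
Cutting off the function of the smaller crack in $B_{2r}(z)$ shows that
$\int|\nabla(\psi^r-\psi)|^2\le Cr$. If $G(z)=0$, then (\ref{Recip}) gives
$E(K)-E(K_r)=o(r)$.

Suppose that $G(z)>0$ and that the rescaled $K_r$ converge to $(-\infty,s]$. A blow-up limit
of $\psi^r$ is harmonic off this ray, zero on it, and $C^{1/2}$. So it is a multiple of
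$\re\sqrt{z-s}$. The factor is the same as for $\psi$, because the difference has finite
energy. Passing to the limit in (\ref{Recip}) and evaluating on a large circle, we get
\begin{equation}\label{Rate}
E(K)-E(K_r)=(sG(z)+o(1))\,r .
\end{equation}
The choice $K_r=K\cup[z,z+r]$ proves (1).

For (2), the proper subcontinuum $K\setminus\Gamma$ cannot contain all the non-cut points of
$K$ \cite[Corollary 6.7]{N}. Let $z\in\Gamma$ be a non-cut point. It has arbitrarily small
connected open neighborhoods $O$ in $K$ such that $K\setminus O$ is connected
\cite[Lemma 6.1]{BS}. Take $K_r=K\setminus O$ and $r=\sup_O|\cdot-z|\le\H^1(O)$.
Minimality gives $E(K_r)-E(K)\ge\mu r$, so $G(z)>0$. A limit of the rescaled $K_r$ has no
bounded component, so it is $(-\infty,s]$ with $-1\le s\le0$. Now (\ref{Rate}) gives
$G(z)\ge\mu$. \qed

\section{Conformal Coordinates at the Crack-Tip.}\label{SecChart}

\begin{definition}
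A chart of radius $R$ for $K\in\K$ is a univalent map $Z:\UH\to\C$ that extends to a
continuous map $\overline{D_R^+}\to\Omega$, with $Z(D_R^+)\cap K=\emptyset$ and
$Z([-R,R])\subset K$.
\end{definition}

By reflection, $F=(u+i\psi)\circ Z$ is holomorphic in $D_R$ and real on $\R$, and
$\int_{D_R^+}|F'|^2\le E$. For $|x|<R$ we put
$$
\G(x)=\frac{\pi F'(x)^2}{p(x)}.
$$

We call $K_1\in\K$ an {\sl $\epsilon$-extension of $K$ at $x$} if $K\subset K_1$ and
$K_1\setminus K\subset Z(x+D_\epsilon^+)$. Here $|x|\le R/2$ and $\epsilon/R$ is small.
Filling in $Z^{-1}(K_1\setminus K)$ gives a hull, with map $f_1$ and capacity $c_1$. Then
$Z_1=Z\circ f_1$ is a chart for $K_1$ of radius $R-4\epsilon$; its continuity follows from
local connectedness and Carath\'eodory's theorem. The function $\psi_1$ vanishes on the
image of the hull. We state the next lemma for $x=0$; other points are reached by a
translation.

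\begin{lem}\label{LemVar}
Fix the load, and let $K_1,K_2$ be $\epsilon$-extensions of $K$ at $0$. The following hold
with constants depending only on $R$ and $E(K)$.
\begin{enumerate}
\item $\sup_{D_{R/8}}|F_2'-F_1'|\le C\sup_{|w|\ge R/4}|f_2^{-1}-f_1^{-1}|$.
\item There is a number $v$, $|v|\le C$, independent of $K_1,K_2$ and depending continuously
on the load, such that if $K_1\subset K_2$ then
$$
F_2'(x)-F_1'(x)=(c_2-c_1)(v+O(\epsilon))\quad\textrm{for }|x|\le10\epsilon .
$$
\item $E(K)-E(K_1)=2\pi c_1(F'(0)^2+O(\epsilon))$.
\end{enumerate}
\end{lem}
\textsl{Proof:} We identify $D_R^+$ with its image. Let $\chi$ be a radial cut-off function
in $w$, equal to $1$ on $D_{R/3}$ and supported in $D_{R/2}$, extended by zero outside the
chart. By density and Poincar\'e's inequality in $D_R^+$, multiplication by $\chi$ is
bounded on $V_K$ and $V_{K_j}$. So (\ref{Recip}) holds for this $\chi$. Put
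$$
\psi_{in}=\im\big((F_2-F_1)\circ f_2^{-1}\big),\qquad\psi_{out}=\psi_2-\psi_1,\qquad
\Psi=\chi\psi_{in}+(1-\chi)\psi_{out}\in V_{K_2},
$$
with $\psi_{in}=0$ on the hull of $K_2$. For $R/4<|w|<3R/4$ we have
$$
\psi_{out}-\psi_{in}=e:=\im(F_1\circ f_2^{-1}-F_1\circ f_1^{-1}).
$$
If $\eta\in V_{K_2}$, then $\psi_{in}$ is orthogonal to $\chi\eta$ by harmonicity, and
$\psi_{out}$ is orthogonal to $(1-\chi)\eta$ by (\ref{Dual}). Therefore
\begin{equation}\label{Trans}
\int\nabla\Psi\cdot\nabla\eta=\int(\eta\nabla e-e\nabla\eta)\cdot\nabla\chi .
\end{equation}
The function $e$ is harmonic and vanishes on $\R$. Hence
$\|\nabla\Psi\|_{L^2}\le C\sup|e|$, and (1) follows. In particular $F_j'=F'+O(\epsilon^2)$
on $D_{R/8}$. Since the bound controls $\psi_{out}$ as well, the same is true on $D_{0.7R}$.

If $K_1\subset K_2$, then $f_2^{-1}\circ f_1$ removes a hull of capacity $c_2-c_1$ contained
in $D_{4\epsilon}$. By (\ref{Hull}), near the support of $\nabla\chi$,
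$$
e=(c_2-c_1)(e_0+O(\epsilon)),\qquad e_0=\im(2F'(w)/w).
$$
Let $\Psi_0\in V_K$ solve (\ref{Trans}) with $e_0$ in place of $e$, for all $\eta\in V_K$.
In $D_{R/3}^+$ we have $\Psi_0=\im V$ with $V$ holomorphic and real on $\R$. Cutting
$\Psi_0$ off in $D_{2\epsilon}$ shows that its distance to $V_{K_2}$ is $O(\epsilon)$. Hence
$\Psi=(c_2-c_1)(\Psi_0+O(\epsilon))$ in norm. Interior estimates give
$F_2'-F_1'=(c_2-c_1)(V'+O(\epsilon))$ on the curve $f_2^{-1}(\partial D_{R/5})$, and the
maximum principle gives the same inside it. This proves (2) with $v=V'(0)$.

For (3) we insert in (\ref{Recip}) the expansion
$F_1\circ f_1^{-1}=F_1+2c_1F_1'/w+O(c_1\epsilon)$. By Green's formula the holomorphic part
contributes nothing. The pole contributes $2\pi c_1F'(0)F_1'(0)$. \qed

\begin{lem}\label{LemG}
We have $\G(x)\le G(Z(x))$. Conversely, suppose that $G(z)>0$ and that, near $z$, the
function $\psi$ vanishes outside $Z(D_{R/2}^+)$. Then $z=Z(x)$ for some $x$ with
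$\G(x)=G(z)$.
\end{lem}
\textsl{Proof:} Lemma \ref{LemKoebe} gives $|Z(x+iy)-Z(x)|\le p(x)y^2/2$. By Lemma
\ref{LemMon},
$$
(\im F(x+iy))^2\le\Big(\frac2\pi G(Z(x))+o(1)\Big)|Z(x+iy)-Z(x)| .
$$
This proves the first statement.

For the second take $z_n=z+r_n\tau$ along a blow-up sequence. Then
$|\psi\nabla\psi|(z_n)\to G(z)/\pi$. So $z_n=Z(w_n)$ and, along a subsequence,
$w_n\to x\in\R$ with $Z(x)=z$. We have
$|\psi\nabla\psi|(z_n)=(F'(x)^2+o(1))e^{-h(w_n)}$. By Lemma \ref{LemKoebe},
$\liminf h(w_n)\ge h(x+iy)$ for every $y>0$. Thus $G(z)\le\G(x)$. \qed

\vspace{2mm}

The hypothesis on $\psi$ holds at every point added by an $\epsilon$-extension near $0$, in
the chart of that extension.

Our basic competitor is the {\sl geodesic continuation} $K_s=K\cup Z(x+i[0,2\sqrt s])$ from
a point with $p(x)<\infty$. It has capacity $s$ and constant driving function $x$. Applying
Lemma \ref{LemVar}(3) in the charts $Z_s$, we find
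\begin{equation}\label{Geod}
E(K)-E(K_s)=2\pi\int_0^sF_{s'}'(x)^2\,ds',\qquad
\H^1(K_s\setminus K)=2\int_0^se^{h(x+2i\sqrt{s'})}\,ds' .
\end{equation}

\begin{prop}\label{PropReg}
Let $|x|\le R/2$ and $\G(x)\ge\mu\ge1$. Suppose that no extension of $K$ inside $Z(D_R^+)$
lowers $E+\mu\H^1$. Then $\G(x)=\mu$, and $(Z,x)$ is $M$-regular. Here $M$ depends only on
$R$ and on upper bounds for $E(K)$ and $1/|Z'(iR)|$.
\end{prop}
\textsl{Proof:} By Lemma \ref{LemKoebe} and Koebe's distortion theorem $p(x)$ is bounded
below, and hence so is $|F'(x)|$. Lemma \ref{LemVar}(2) then gives
$F_s'(x)^2\ge F'(x)^2(1-Cs)$ for $s\le s_0$. From (\ref{Geod}),
$$
\frac{\G(x)}{\mu}\,p(x)(1-Cs)\le\frac1s\int_0^se^{h(x+2i\sqrt{s'})}ds'
\le\frac12p(x)+\frac12e^{h(x+i\sqrt{2s})}.
$$
Therefore $\G(x)=\mu$, and $\log p(x)-h(x+iy)\le Cy^2$ for $y\le y_0$. For larger $y$ use
$|y\partial_yh|\le4$. \qed

\section{Convergence of the Discrete Cracks.}\label{SecConv}

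In Sections \ref{SecConv}--\ref{SecSym}, $K(t)$ is a limit evolution that is progressive on
$[a,b]$. We fix $z_*\in\Omega\cap K(b)\setminus K(a)$ and put $t_*=t(z_*)$.

By monotonicity, (\ref{Length}) holds uniformly on $[a,b]$. So the increments of $K^n$ at
times in $(a,b]$ have uniformly small length. The Hausdorff distance between nested continua
is at most the difference of their lengths. Hence $K(t)$ is continuous on $[a,b]$, and
$K^n(t_n)\to K(t)$ whenever $t_n\to t$ in $[a,b]$.

\begin{prop}\label{PropArc}
Every $z\in\Omega\cap K(b)\setminus K(a)$ is critical at time $t(z)$. Near $z_*$ the set
$K(b)$ is a simple arc $\gamma$ along which $t(\cdot)$ is strictly increasing, and $z_*$ is
not its first point. While $K(t)$ ends on $\gamma$ near $z_*$, this end is its only possible
critical point near $z_*$.
\end{prop}
\textsl{Proof:} The point $z$ is a limit of points created by the scheme at times tending to
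$t(z)$. By Lemma \ref{LemTip}(2) the components of the increments through these points
contain critical points. Their diameters tend to zero. Upper semicontinuity of $G$ proves
the first statement.

By Lemma \ref{LemTip}(1), (\ref{Cont}), monotonicity and compactness, there is a $\rho>0$
such that $\Phi(z,2\rho)<1+\epsilon_0/2$ for all $t\in[a,b]$ and all $z\in K(t)$ near $z_*$.
By (\ref{Flat}), critical points near $z_*$ are flat below $\rho$. This remains true for all
$(g,K)$ close enough to some $(g(t),K(t))$.

\vspace{1mm}

{\bf Claim:} {\sl Let $K\subset K'$, let $z$ be flat for $K$ and $z'$ be flat for $K'$, and
let $0<d=|z-z'|\le\rho/5$. Then $z'\notin K$.}

\vspace{1mm}

{\sl Proof of the Claim:} Pick $z''\in K$ with $|z''-z|=3d$. If $z'\in K$, flatness at $z$
at scale $5d$ shows that $z-z'$ and $z''-z'$ point in nearly opposite directions. This
contradicts flatness at $z'$ at the same scale.

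\vspace{1mm}

Let $B$ be a small closed disc about $z_*$, disjoint from $K(a)$, and let $X=K(b)\cap B$. By
the Claim, $t(\cdot)$ is injective on $X$. For $z'\in X$ the set $\{z\in X;\,t(z)\le t(z')\}$
is closed. So is $\{z\in X;\,t(z)\ge t(z')\}$. Indeed, a limit point $z\ne z'$ of this set
is critical at some time $\ge t(z')$, so $z\notin K(t(z'))$ by the Claim.

The component of $X$ through $z_*$ is a neighborhood of $z_*$ in $K(b)$. We have just seen
that all its points, apart from an earliest and a latest one, separate the earlier points
from the later ones. It is therefore an arc \cite[Theorem 6.17]{N}, and $t(\cdot)$ is
monotone along it. Since $K(t_*)$ is connected, $z_*$ is not the first point. The last
statement is again the Claim. \qed

\vspace{2mm}

Next we choose coordinates. Let $t_1$ be the creation time of a point of $\gamma$ slightly
beyond $z_*$, or $t_1=t_*$ if $\gamma$ ends at $z_*$. By the Schoenflies theorem there is a
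small Jordan domain $U\ni z_*$ such that $K(t_1)\cap\overline U$ is a terminal subarc of
$\gamma\cap K(t_1)$, with only its first point on $\partial U$.

Let $Z_0$ map $\UH$ conformally onto $U\setminus K(t_*)$, with $Z_0(0)=z_*$. It is a chart
for $K(t_*)$. Let $F_*$ be the corresponding function at time $t_*$. By Lemma \ref{LemG},
$F_*'(0)\ne0$. Composing with a M\"obius map of $\UH$ that fixes $0$, we may arrange that
the radius is $2$, that $Z_0(\overline{D_2^+})\subset U$, and that
\begin{equation}\label{Normal}
F_*''(0)=0 .
\end{equation}
Embed $Z_0$ in a Loewner chain $Z_c$, $c_0\le c\le c_1$, for $\gamma$ in $U$, with
$c_0<0\le c_1$. We take the interval so short, decreasing $t_1$ if necessary, that
$Z_c(\overline{D_1^+})\subset U$ and $|\lambda|\le1/10$. With $t_j=t(\gamma(c_j))$, the
crack $K(t)\cap\overline U$ ends at $\gamma(c(t))$ for $t\in[t_0,t_1]$, where $c(t)$ is
continuous and nondecreasing.

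Fix a point of $U\setminus K(t_1)$, and let $U^n(t)$ be the component of $U\setminus K^n(t)$
that contains it.

\begin{prop}\label{PropCharts}
There are conformal maps $Z^n_t=Z^n_{t_0}\circ f_{A^n(t)}$ of $\UH$ onto $U^n(t)$, where
$A^n(t)$ is a hull of capacity $c^n(t)-c_0$, with the following property. If $t_n\to t$ in
$[t_0,t_1]$, then $c^n(t_n)\to c(t)$ and $Z^n_{t_n}\to Z_{c(t)}$ uniformly on
$\overline\UH$. In particular $Z^n_t$ is a chart of radius $1$ for $K^n(t)$ when $n$ is
large.
\end{prop}
\textsl{Proof:} Let $L_n=K^n(t_n)\cap\overline U$ and $L=K(t)\cap\overline U$. By
(\ref{Length}) and the Go\l ab theorem outside $\overline U$, we have
$\limsup\H^1(L_n)\le\H^1(L)$. The set $L_n$ contains an arc $\gamma_n$ from $\partial U$ to
a point that tends to the tip of $L$. Any limit of these arcs runs through $L$ from end to
end and is no longer than $L$. So $\gamma_n\to L$ uniformly in the arclength
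parametrization, and $\H^1(L_n\setminus\gamma_n)\to0$. Every point of $L_n$ is thus joined
to $\gamma_n\cup\partial U$ by an arc in $L_n$ of length $o(1)$.

It follows that the continua $L_n\cup\partial U$, and with them the complements of
$U^n(t_n)$, are uniformly locally connected. For bounded domains with this property,
Carath\'eodory convergence implies uniform convergence of the Riemann maps
\cite[Corollary 2.4]{P}. In particular we may choose $Z^n_{t_0}\to Z_{c_0}$ uniformly.

The components of later increments that meet $\overline U$ are small and contain critical
points. By Proposition \ref{PropArc} they lie within $o(1)$ of $\gamma[c_0,c_1]$. Hence
$A^n(t)=\UH\setminus(Z^n_{t_0})^{-1}(U^n(t))$ is a uniformly bounded family of hulls.
Carath\'eodory's theorem gives $f_{A^n(t_n)}\to f_{c_0,c(t)}$. The capacities converge, and
$Z^n_{t_n}\to Z_{c(t)}$ locally uniformly, hence uniformly. \qed

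\section{Variations of the Toughness.}\label{SecVar}

A {\sl growth step} is a time $j\delta_n\in(t_0,t_1]$ at which $K^n\cap\overline U$ changes.
Throughout this section we consider a sequence of growth steps $t_n\to t$. We suppress the
index $n$, and $o(1)$ refers to $n\to\infty$. We write $c=c(t)$ and $\lambda=\lambda(c)$,
and $F$ is the function of $(g(t),K(t))$ in the chart $Z_c$. All other cracks in this
section carry the load $g(t_n)$.

Let $K^+=K^n(t_n)$. Let $K^-$ be obtained from $K^+$ by deleting those components of the
latest increment that meet $\overline U$. The charts $Z^-$ and $Z^+$ of Proposition
\ref{PropCharts}, taken before and after the step, are charts for $K^-$ and $K^+$. For
$\mu\ge1$ put
$$
m(\mu)=\min\{E(K)+\mu\H^1(K\setminus K^-);\ K\in\K,\ K^-\subset K\subset K^-\cup\overline U\}.
$$
Let $K^\mu$ be a minimizer and $\ell(\mu)=\H^1(K^\mu\setminus K^-)$. The deleted components
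lie in $U$ for large $n$, so by (\ref{Scheme}) we may take $K^1=K^+$. The function $m$ is
concave and $\ell(\mu)$ is a supergradient. In particular $0\le\ell(\mu)\le\ell(1)=o(1)$.

\begin{lem}\label{LemAux}
The following holds uniformly in those $\mu\ge1$ for which $\ell(\mu)>0$. The crack $K^\mu$
is an $o(1)$-extension of $K^-$ at $\lambda$. In its chart $Z^\mu$ there is an $M$-regular
point $x^\mu=\lambda+o(1)$ with $\G^\mu(x^\mu)=\mu$, where $M$ does not depend on the
sequence of steps. The pair $(Z_c,\lambda)$ is $M$-regular too. With $p$ and $\tau$ as in
(\ref{TipExp}),
$$
p^\mu\to p(c),\quad\tau^\mu\to\tau(c),\quad(F^\mu)'(x^\mu)\to F'(\lambda),\quad
\pi F'(\lambda)^2=p(c),\quad\mu\to1 .
$$
\end{lem}
\textsl{Proof:} We have $K^\mu\to K(t)$. By Lemma \ref{LemTip}(2) each component $\Gamma$
of $K^\mu\setminus K^-$ contains a point $z$ with $G(z)\ge\mu$. By Proposition \ref{PropArc},
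$\Gamma$ lies within $o(1)$ of $\gamma(c)$, and $z$ is flat. Fix a small $r_0$. The
polygonal line through the points $z+\frac r2\tau_r$, $r=2^{-j}r_0$, avoids $K^\mu$. It
joins $z$, inside $U$, to a point at a fixed distance from the crack. Therefore
$\Gamma\subset Z^-(\UH)$. The maps $Z^-$ converge uniformly to $Z_c$, and $\lambda$ is the
only preimage of $\gamma(c)$. So $(Z^-)^{-1}(\Gamma)$ tends to $\lambda$.

Lemma \ref{LemG} and Proposition \ref{PropReg} now provide $x^\mu$. Since $Z^\mu\to Z_c$,
the convergence of $p^\mu$ and $\tau^\mu$ follows from Lemma \ref{LemKoebe}. By (\ref{Cont}),
$(F^\mu)'\to F'$ locally uniformly. The case $\mu=1$ gives $\pi F'(\lambda)^2=p(c)$, and
then $\mu=\G^\mu(x^\mu)\to1$. \qed

\vspace{2mm}

Write $x^+=x^1$ and $p^+=p^1$. Let $x^-$ and $p^-$ be the values of $x^+$ and $p^+$ at the
preceding growth step; we disregard the first step. The chart $Z^-$ has not changed since
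that step. So Lemma \ref{LemAux}, applied to the preceding steps, shows that $(Z^-,x^-)$ is
$M$-regular and that $x^-\to\lambda$. Let $q$ be the capacity added in the present step, and
$$
d=x^+-x^-,\qquad N(t)=\frac{F''(\lambda)}{F'(\lambda)}.
$$
The next proposition is the main estimate of the paper.

\begin{prop}\label{PropStep}
Let $\sigma\in\R$ be such that, uniformly in those $\mu$ for which $\ell(\mu)>0$,
\begin{equation}\label{Sigma}
\liminf_{y\to0}\frac4{y^2}\big(\log p^\mu-h^\mu(x^\mu+iy)\big)\ge\sigma-o(1).
\end{equation}
Then
\begin{equation}\label{Step}
\log\frac{p^+}{p^-}\le2N(t)\,d-\sigma q+o(q+|d|).
\end{equation}
\end{prop}
\textsl{Proof:} Let $v$ be the number given by Lemma \ref{LemVar}(2) for $K^-$ at $\lambda$,
and put $\Theta=2v/F'(\lambda)$. It is bounded. It carries the response of the rest of the
body, and it will cancel. Fix $\varepsilon>0$ and put $k=\varepsilon-\Theta-\sigma$.

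\vspace{1mm}

{\bf Claim 1:} {\sl For large $n$ we have $k>0$, and $m''(\mu)\le-2p^\mu/k$ for a.e. $\mu$
with $\ell(\mu)>0$.}

\vspace{1mm}

{\sl Proof of Claim 1:} Let $K_s$ be the geodesic continuation of $K^\mu$ from $x^\mu$. For
small $s$ both cracks are $o(1)$-extensions of $K^-$. From (\ref{Geod}), Lemma
\ref{LemVar}(2) and (\ref{Sigma}) we get, for all sufficiently small $s$,
$$
E(K^\mu)-E(K_s)\ge2\mu p^\mu\Big(s+\frac{\Theta-o(1)}2s^2\Big),\qquad
\H^1(K_s\setminus K^\mu)\le2p^\mu\Big(s-\frac{\sigma-o(1)}2s^2\Big).
$$
We use $K_s$ as a competitor for the toughness $\mu-\nu$. Since $\mu\to1$, for large $n$ and
small $s,\nu\ge0$ this gives
$$
m(\mu-\nu)\le m(\mu)-\nu\ell(\mu)-2p^\mu\Big(\nu s-\frac{k-\varepsilon/2}{2}s^2\Big).
$$
The choice $\mu=1$, $\nu=0$ shows that $k\ge\varepsilon/2$. For $\mu>1$ the choice $s=\nu/k$
gives
$$
m(\mu-\nu)\le m(\mu)-\nu\ell(\mu)-p^\mu\nu^2/k .
$$
A concave function has a second order Taylor expansion almost everywhere, and at such points
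$m'=\ell$. The claim follows.

\vspace{1mm}

{\bf Claim 2:} {\sl The number $\mu_0=\G^-(x^-)$ satisfies $\log\mu_0\le(k+o(1))q$.}

\vspace{1mm}

{\sl Proof of Claim 2:} We may assume that $\mu_0>1$. If $1\le\mu<\mu_0$, a short geodesic
continuation of $K^-$ from $x^-$ lowers $E+\mu\H^1$, so $\ell(\mu)>0$. Since $m$ is concave
and nondecreasing, Claim 1 gives
$$
\ell(1)\ge-\int_1^{\mu_0}m''\,d\mu\ge(2p(c)-o(1))\frac{\mu_0-1}{k}.
$$
On the other hand, minimality and Lemma \ref{LemVar}(3) give
$$
\ell(1)\le E(K^-)-E(K^+)=(2p(c)+o(1))q .
$$
Hence $\mu_0-1\le(k+o(1))q$, which proves the claim.

\vspace{1mm}

Since $\G^+(x^+)=1$, Lemma \ref{LemVar}(2) yields
$$
\log\frac{p^+}{p^-}=\log\mu_0+2\log\frac{(F^+)'(x^+)}{(F^-)'(x^-)}
=\log\mu_0+\Theta q+2N(t)d+o(q+|d|).
$$
We insert Claim 2. As $\varepsilon$ is arbitrary, (\ref{Step}) follows. \qed

\section{Local Symmetry and the Equation for the Path.}\label{SecSym}

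We use Proposition \ref{PropStep} twice. It holds along every convergent sequence of growth
steps, so by compactness its error term is uniform over the steps. Every $c\in[c_0,c_1]$ is
a limit of values of $c^n$ at growth steps. By Lemma \ref{LemAux}, all the pairs
$(Z_c,\lambda(c))$ are therefore $M$-regular.

\begin{lem}\label{LemLip}
There is an $L$ such that $|d|\le Lq$ at all growth steps when $n$ is large. The function
$\lambda$ is $L$-Lipschitz, and $\gamma$ is a $C^{1,1/2}$ curve with $\dot\gamma=2p\tau\ne0$.
\end{lem}
\textsl{Proof:} By Lemma \ref{LemKoebe}, (\ref{Sigma}) holds with $\sigma=0$. The numbers
$N(t)$ that occur are bounded, because $\pi F'(\lambda)^2=p(c)$ is bounded below. Combining
(\ref{Step}) with Lemma \ref{LemTwo}, we get
$$
\frac{d^2}{d^2+q}\le C(q+|d|).
$$
The right side tends to zero, so $d^2\le q$ for large $n$. Then $d^2\le2Cq(q+|d|)$, that is,
$|d|\le Lq$. Summing over the steps and letting $n\to\infty$ shows that $\lambda$ is
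$L$-Lipschitz. The rest is Lemma \ref{LemLoewner}(2). \qed

\vspace{2mm}

The value $\sigma=0$ ignores what a continuation gains by moving away from the bends of the
old crack. To recover this gain we apply Bieberbach's inequality to the recent part of the
crack only.

\begin{prop}\label{PropZero}
Under the normalization (\ref{Normal}), the Lipschitz constant of $\lambda$ on $[-s,0]$
tends to zero as $s\to0$.
\end{prop}
\textsl{Proof:} Fix $\hat c\in[-s,0)$. On $Z_{\hat c}(\UH)$ define the smooth function
$$
\omega(z)=\log\left|\frac{Z_{\hat c}'(w)}{w-\lambda(\hat c)}\right|,\qquad w=Z_{\hat c}^{-1}(z).
$$

{\bf Claim:} {\sl If $c>\hat c$, then (\ref{Sigma}) holds with
$\sigma=-\frac{d}{dc}\omega(\gamma(c))$.}

\vspace{1mm}

{\sl Proof of the Claim:} Let $\hat Z=Z^n_{\hat t}$, where $c(\hat t)=\hat c$. Define
$\omega_n$ as $\omega$, with $\hat Z$ in place of $Z_{\hat c}$. Then $\omega_n\to\omega$ in
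$C^1$ near $\gamma(c)$. We have $Z^\mu=\hat Z\circ f$ for a hull map $f$. The function
$Y=\frac12(f-\lambda(\hat c))^2$ is univalent in $\UH$, and
$$
h^\mu(w)=h_Y(w)+\omega_n(Z^\mu(w)).
$$
By Lemma \ref{LemKoebe}, $h_Y$ decreases along vertical lines. Together with (\ref{TipExp})
this gives
$$
\log p^\mu-h^\mu(x^\mu+iy)\ge\omega_n(Z^\mu(x^\mu))-\omega_n(Z^\mu(x^\mu+iy))
=-\frac{y^2}2p^\mu\,\tau^\mu\cdot\nabla\omega_n+O(y^3).
$$
Since $2p^\mu\tau^\mu\to\dot\gamma(c)$, the claim follows.

\vspace{1mm}

Put $Q(c)=\log p(c)-\omega(\gamma(c))$. Let $\hat c<c'<c''<0$. We sum (\ref{Step}) over the
growth steps with $c'\le c^n\le c''$, use $|d|\le Lq$, and let $n\to\infty$. The result is
\begin{equation}\label{Qmon}
Q(c'')-Q(c')\le2L\,N_s\,(c''-c'),\qquad N_s=\sup\{|N(t)|;\ -s<c(t)<0\}.
\end{equation}
The times in this supremum tend to $t_*$ as $s\to0$. By (\ref{Cont}) and (\ref{Normal}),
$N_s\to0$.

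By Lemma \ref{LemLoewner}(1), $Q(c')\to0$ as $c'\to\hat c$. Moreover $e^{Q(c'')}$ is the
number $p$ of the map $\frac12(f_{\hat c,c''}-\lambda(\hat c))^2$ at $\lambda(c'')$. The map
$\frac12(w-\lambda(\hat c))^2$ is $0$-regular at $\lambda(\hat c)$, with $p=1$. So Lemma
\ref{LemTwo} and (\ref{Qmon}) give
$$
a_0\frac{\bar d^2}{\bar d^2+\bar q}\le Q(c'')\le2LN_s\bar q,\qquad
\bar d=\lambda(c'')-\lambda(\hat c),\quad\bar q=c''-\hat c .
$$
For small $s$ we have $\bar d^2\le L^2\bar q^2\le\bar q$. Hence
$|\bar d|\le(4LN_s/a_0)^{1/2}\bar q$. \qed

\begin{thm}\label{ThmSym}
Let $K(t)$ be a limit evolution, progressive on $[a,b]$, and let
$z_*\in\Omega\cap K(b)\setminus K(a)$. Near $z_*$ the set $K(b)$ is a simple $C^{1,1/2}$ arc
along which $t(\cdot)$ is strictly increasing, and (\ref{Sym}) holds at $z_*$ at time
$t(z_*)$.
\end{thm}
\textsl{Proof:} The first part is Proposition \ref{PropArc} and Lemma \ref{LemLip}. By
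Proposition \ref{PropZero} and Lemma \ref{LemLoewner}(3), $\Lambda_0'(iy)\to0$ as $y\to0$.
Since $\Lambda_0'$ is bounded in every cone at $0$, Montel's theorem shows that it tends to
zero in every cone. There we have
$$
Z_0(w)=z_*-\tfrac12p\tau w^2+o(|w|^3),\qquad F_*(w)=F_*(0)+F_*'(0)w+O(|w|^3).
$$
Put $\zeta=\bar\tau(z-z_*)=re^{i\theta}$. In a sector $|\theta|\le\pi-\epsilon$ the first
expansion inverts to $w=i\sqrt{2\zeta/p}+o(r)$. By Proposition \ref{PropArc} and Lemmas
\ref{LemTip} and \ref{LemG}, $\pi F_*'(0)^2=p$. Therefore
$$
u+i\psi=F_*(0)\pm i\sqrt{2/\pi}\,\sqrt\zeta+o(r).
$$
The real part is (\ref{Sym}). \qed

\begin{thm}\label{ThmODE}
For any Loewner chain of charts that describes a part of the new crack in $\Omega$, the
driving function is locally Lipschitz and satisfies (\ref{ODE}).
\end{thm}
\textsl{Proof:} Two chains for the same arc are related near the tip by conformal maps
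$\phi_c$ that are real on $\R$ and $C^1$ in $c$. The driving functions correspond under
$\phi_c$, and the capacities change at the rate $\phi_c'(\lambda)^2$
\cite[Section 4.6.1]{L}. So the Lipschitz property of Lemma \ref{LemLip} holds in every
chain.

By the last formula in the proof of Theorem \ref{ThmSym},
$$
Z_c(w)=\gamma(c)+\textrm{const}\cdot(F_c(w)-F_c(\lambda))^2+o(|w-\lambda|^3)
$$
in cones at $\lambda=\lambda(c)$. Differentiating twice, we find
$\Lambda_c'\to\frac32F_c''(\lambda)/F_c'(\lambda)$. At a Lebesgue point of $\dot\lambda$ the
same limit is $\dot\lambda(c)/2$, by Lemma \ref{LemLoewner}(3). \qed

\vspace{2mm}

{\bf Remark:} {\sl The factor $3$ is the one in the change of coordinates formula of Lawler,
Schramm and Werner \cite{LSW}. Equation (\ref{ODE}) says that the driving function is
instantaneously at rest in the coordinate $u+i\psi$.}

\begin{cor}\label{CorUniq}
Let $g(t)=\alpha(t)g_0$. Suppose that near $z_0\in\Omega$ the set $K_0$ is a simple arc
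ending at $z_0$. Consider two limit evolutions, progressive on $[0,b]$, each of which adds to
$K_0$ a single simple arc in $\Omega\setminus K_0$ issuing from $z_0$. Then one of the two
arcs is an initial part of the other.
\end{cor}
\textsl{Proof:} If not, let $K$ be the union of $K_0$ and the common initial part. Take a
chart for $K$ with the tip at $0$, and let $\lambda_1,\lambda_2$ drive the two continuations.
The quotient $F''/F'$ does not depend on $\alpha$, so we compute it with the load $g_0$. The
tip of $K$ is a limit of critical points, so $F'(0)\ne0$ by Lemma \ref{LemG}. For small $c$,
(\ref{ODE}), Lemma \ref{LemVar}(1) and the Loewner equation give
$$
|\dot\lambda_1(c)-\dot\lambda_2(c)|\le C\sup_{|w|\ge R/4}|f_1^{-1}-f_2^{-1}|
\le C\int_0^c|\lambda_1-\lambda_2| .
$$
Both functions are continuous and vanish at $0$. By Gr\"onwall's inequality they agree for
small $c$, which is a contradiction. \qed

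\section{Evolutions that are not Limits of the Scheme.}\label{SecEx}

In this section $\Omega=B_1(0)$, $K_0=[-1,0]$ and $u_0=\sqrt{2/\pi}\,\im\sqrt z$. For
$0\le t\le1/4$ we let $g(t)$ be $u_0(z-t)$ multiplied by a fixed smooth function that is $1$
near $\partial\Omega$ and $0$ in $B_{1/2}(0)$. We use the chart $Z(w)=-w^2$. Let $K_c^\beta$
be the union of $K_0$ and the image of the slit of capacity $c$ with driving function
$\lambda(s)=\beta s$. This slit is a simple arc \cite{KNK}.

\begin{thm}\label{ThmEx}
For every $\delta$ the scheme has the unique solution $K_j^\delta=[-1,j\delta]$. On the other
hand, there are $T,\beta_0>0$ such that for every $|\beta|\le\beta_0$ there is a strictly
increasing Lipschitz function $c(t)$ for which $K^\beta_{c(t)}$ is a progressive
quasi-static evolution on $[0,T]$.
\end{thm}
\textsl{Proof:} We divide the proof into four claims.

\vspace{1mm}

{\bf Claim 1:} {\sl The only minimizer of $J(g(t),\cdot)$ in $\K$ is $[-1,t]$.}

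\vspace{1mm}

{\sl Proof of Claim 1:} Bonnet and David \cite{BD} proved that $u_0(z-t)$, with the crack
$(-\infty,t]$, minimizes the Mumford-Shah energy in every disc. A competitor in $B_1(0)$ can
be extended to $B_2(0)$ by this pair. So $[-1,t]$ is a minimizer, and the extension of any
other minimizer $(u,K)$ is minimal in $B_2(0)$. Its conjugate $\psi$ is continuous and
vanishes on the crack. By the identity theorem $(u+i\psi)^2=-\frac2\pi(z-t)$ in the outer
component of the complement of the crack. The boundary of that component in $B_2(0)$
therefore lies in $(-\infty,t]$, and so $K\subset[-1,t]$. Equality holds because $z-t$ has a
holomorphic square root off the crack.

This proves the first statement of the theorem, and shows that $K_0$ is stable for $g(0)$.

\vspace{1mm}

{\bf Claim 2:} {\sl Let $\G(t,c)$ be the value of $\G$ at the tip of $K_c^\beta$ for the load
$g(t)$. If $|\beta|$, $t$ and $\epsilon$ are small, and $K'\supset K_c^\beta$ is an
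$\epsilon$-extension of $K_0$ at $0$ with capacity $c+q$, then}
\begin{equation}\label{Stiff}
\G_{K'}(x)\le e^{-2q}\,\G(t,c)\quad\textrm{for }q>0,\ |x|\le10\epsilon .
\end{equation}

{\sl Proof of Claim 2:} For $(g(0),K_0)$ we have $F=-\sqrt{2/\pi}\,w$. The function
$\im(2/w-2w)$ vanishes on $\R$ and has zero normal derivative on $|w|=1$. So in the proof of
Lemma \ref{LemVar} we have $\Psi_0=\im V+(1-\chi)e_0$ with $V=-2F'w$, that is, $v=-2F'$. Put
$d=x-\beta c$. Since $F''=0$, Lemma \ref{LemVar} gives, as $t,\epsilon\to0$,
$$
2\log\frac{F_{K'}'(x)}{F_c'(\beta c)}=-4q+o(q+|d|).
$$
By Lemma \ref{LemLoewner}(4) the tip of $K_c^\beta$ is $C\beta^2$-regular. For small $\beta$,
Lemma \ref{LemTwo} gives
$$
\log\frac{p_{K'}(x)}{p(c)}\ge a_0\frac{d^2}{d^2+q}-\frac12(d^2+q)
\ge2\sqrt{a_0}\,|d|-\frac32(d^2+q).
$$
Subtracting the two estimates proves (\ref{Stiff}).

\vspace{1mm}

{\bf Claim 3:} {\sl For small $t$ the equation $\G(t,c(t))=1$ defines a strictly increasing
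Lipschitz function with $c(0)=0$, and $K^\beta_{c(t)}$ satisfies (\ref{Balance}).}

\vspace{1mm}

{\sl Proof of Claim 3:} The function $\G(t,c)$ is continuous and $\G(0,0)=1$. By
(\ref{Stiff}), $\log\G(t,c)+2c$ is nonincreasing in $c$. On $\partial\Omega$ we have
$\dot g(0)=g(0)/2$. Since $F'$ is linear in the load, $\partial_t\log\G\to1$ as $(t,c)\to0$.
This gives $c(t)$. By Lemma \ref{LemVar}(3) and Lemma \ref{LemLoewner}(2), the function
$J(g(t),K_c^\beta)$ is $C^1$, with
$$
\partial_cJ=2p(c)(1-\G(t,c)),\qquad\partial_tJ=2\int\nabla u\cdot\nabla\dot g .
$$
The chain rule gives (\ref{Balance}).

\vspace{1mm}

{\bf Claim 4:} {\sl $K^\beta_{c(t)}$ is stable for $g(t)$ if $t$ is small, uniformly in
$\beta$.}

\vspace{1mm}

{\sl Proof of Claim 4:} Otherwise there are $t_n\to0$ and $\beta_n$ such that the minimum of
$J(g(t_n),\cdot)$ among the cracks containing $K_n=K^{\beta_n}_{c(t_n)}$ is attained at some
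$K_n'\ne K_n$. We have $J(g(t_n),K_n)\to J(g(0),K_0)$. By Claim 1, (\ref{Cont}) and the
Go\l ab theorem, $K_n'\to K_0$ and $\H^1(K_n'\setminus K_n)\to0$.

The origin is the only critical point of $K_0$. By Lemma \ref{LemTip}(2), the components of
$K_n'\setminus K_n$ that meet $B_{1/2}(0)$ tend to the origin. Let the other components have
lengths $\ell_i$, and delete them to obtain $K_n''$. Reflecting $u''-u_0(z-t_n)$ across the
slit and across $\partial\Omega$ shows that $|\nabla\psi''|\le C$ outside $B_{1/4}(0)$. Each
deleted component lies within distance $\ell_i$ of a point $z_i\in K_0$. Cutting $\psi''$ off
in the discs $B_{2\ell_i}(z_i)$, we obtain
$$
\sum\ell_i\le E(K_n'')-E(K_n')\le C\sum\ell_i^2 .
$$
So for large $n$ there are no such components, and $K_n'$ is an $o(1)$-extension of $K_0$ at
$0$. By Lemmas \ref{LemTip}(2) and \ref{LemG} there is a point $x=o(1)$ with
$\G_{K_n'}(x)\ge1$. This contradicts (\ref{Stiff}). \qed

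\appendix

\section{Analysis of Univalent Functions at a Tip.}

\subsection{Monotonicity along geodesics.}

By a cone at $x$ we mean a set $\{|\re w-x|\le\kappa\im w\}$. Constants may depend on
$\kappa$.

\begin{lem}\label{LemKoebe}
For every univalent $Z:\UH\to\C$ we have $-4\le y\,\partial_yh(x+iy)\le0$. If $(Z,x)$ is
$M$-regular, then $|\Lambda'|\le C\sqrt M$ in cones at $x$. In these cones
$e^{\Lambda}\to-p\tau$, where $p=p(x)$ and $|\tau|=1$, and
\begin{equation}\label{TipExp}
Z(w)=Z(x)-\tfrac12p\tau(w-x)^2\big(1+O(\sqrt M|w-x|)\big)\quad\textrm{as }w\to x.
\end{equation}
If $(Z_n,x_n)$ are $M$-regular, $Z_n\to Z$ locally uniformly with $Z$ univalent, and
$x_n\to x$, then $(Z,x)$ is $M$-regular and $p_n\tau_n\to p\tau$.
\end{lem}
\textsl{Proof:} The function
$$
\varphi(\zeta)=\frac{Z\big(x+iy\frac{1+\zeta}{1-\zeta}\big)-Z(x+iy)}{2iyZ'(x+iy)}
=\zeta+a_2\zeta^2+\dots
$$
is univalent in the unit disc, and $a_2=1+iyZ''/Z'(x+iy)$. Thus $y\partial_yh=\re a_2-2$, and
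the first statement is Bieberbach's inequality $|a_2|\le2$.

If $(Z,x)$ is $M$-regular, every interval $[y_1,2y_1]$ contains a $y$ with
$2-\re a_2\le CMy^2$. Write $\varphi(\xi^{-2})^{-1/2}=\xi+\sum b_n\xi^{-n}$, so that
$b_1=-a_2/2$. The area theorem gives
$$
|b_1+1|^2+\sum_{n\ge2}n|b_n|^2\le|b_1+1|^2+1-|b_1|^2=2-\re a_2 .
$$
Hence $\varphi$ is within $C\sqrt My$ of the Koebe function on compact sets. The Koebe
function corresponds to $Z=(w-x)^2$. So $Z''/Z'=1/(w-x)+O(\sqrt M)$ at bounded hyperbolic
distance from $x+iy$. This is the bound on $\Lambda'$. The remaining statements follow by
integration, because $\re\Lambda(x+iy)=h(x+iy)$. \qed

\subsection{The cost of moving sideways.}

\begin{lem}\label{LemTwo}
There are absolute constants $a_0,C>0$ with the following property. Let $(Z,x_0)$ be
$M$-regular, let $A$ be a hull of capacity $q>0$, and let $Z_1=Z\circ f_A$. Then for every
$x_1=x_0+d\in\R$,
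$$
\log\frac{p_1(x_1)}{p(x_0)}\ge a_0\frac{d^2}{d^2+q}-CM(d^2+q).
$$
\end{lem}
\textsl{Proof:} Write $f=f_A$. We first show that
\begin{equation}\label{Side}
\log\frac{|f'(w)|\im f(w)}{\im w}\ge\frac{(\re f(w)-\re w)^2}{q}.
\end{equation}
Every hull is a Carath\'eodory limit of uniformly bounded slits, so we may assume that $A$ is
a slit. Then $f(w)=w_q$, where $\dot w_s=-2/(w_s-\xi_s)$, $w_0=w$ and $\xi_s$ is real.
A direct calculation gives
$$
\frac{d}{ds}\log\big(|\partial_ww_s|\im w_s\big)=\re\frac{2}{(w_s-\xi_s)^2}
+\frac2{|w_s-\xi_s|^2}=(\re\dot w_s)^2 .
$$
The Cauchy-Schwarz inequality gives (\ref{Side}).

Now let $w=x_1+iy$ with $y=2(|d|+\sqrt q)$, and write $f(w)=x_0+X+iY$. Since
$|f(w)-w|\le\sqrt q$, we have $|X|\le y/2$ and $y\le Y\le3y/2$. By Lemma \ref{LemKoebe},
$$
h(f(w))=\frac12\log\Big(1+\frac{X^2}{Y^2}\Big)+\re\Lambda(f(w))
\ge\log p(x_0)+\frac{X^2}{4Y^2}-MY^2-C\sqrt M|X| .
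$$
Using the monotonicity of $h_1$ and then (\ref{Side}), we get
$$
\log p_1(x_1)\ge h_1(w)\ge\log p(x_0)+\frac{X^2}{8Y^2}+\frac{(X-d)^2}{q}-CMY^2 .
$$
One of $|X|$ and $|X-d|$ is at least $|d|/2$, and $Y^2$ is comparable to $d^2+q$. \qed

\subsection{Lipschitz driving functions.}

Integral formulas of the type used below appear in \cite{W}.

\begin{lem}\label{LemLoewner}
Let $Z_s$, $0\le s\le c$, be a Loewner chain with $L$-Lipschitz driving function, where
$L\sqrt c$ is small. Let $\Lambda_s$ be centered at $\lambda(s)$, and let $w=\lambda(c)+iy$.
\begin{enumerate}
\item $f_{0,c}(w)=\lambda(0)+i\sqrt{y^2+4c}+O(Lc)$, and
$\Lambda_c(w)=\Lambda_0(f_{0,c}(w))+O(L\sqrt c)$.
\item If all $(Z_s,\lambda(s))$ are $M$-regular, then $\gamma\in C^{1,1/2}$ and
$\dot\gamma=2p\tau$.
\item If $\frac1s\int_{c-s}^c|\dot\lambda-\beta|\to0$ as $s\to0$, then
$\Lambda_c'(w)\to\beta/2$ as $y\to0$.
\item If $Z_0=-w^2$ and $\lambda(s)=\beta s$, then $(Z_c,\beta c)$ is $C\beta^2$-regular.
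\end{enumerate}
\end{lem}
\textsl{Proof:} Let $W_s=f_{c-s,c}(w)-\lambda(c-s)$, $W_s'=\partial_wW_s$ and
$y_s=\sqrt{y^2+4s}$. Then $W_0=iy$ and $\dot W=-2/W+\dot\lambda(c-s)$. From
$\frac{d}{ds}W^2=-4+O(L|W|)$ we get $W_s=iy_s+O(Ls)$. Also
$\frac d{ds}\log(WW')=\dot\lambda(c-s)/W$. Therefore
\begin{equation}\label{Formula}
W_sW_s'=W_0e^{I_s},\qquad\Lambda_c(w)=\Lambda_0(f_{0,c}(w))+I_c,
\end{equation}
where
$$
I_s=\int_0^s\frac{\dot\lambda(c-s')}{W_{s'}}\,ds'=O\Big(\frac{Ls}{y_s}\Big).
$$
This proves (1).

Let $y\to0$ in (1) and use Lemma \ref{LemKoebe}. We get
$\gamma(c)=\gamma(0)+2p\tau(0)\,c+O(c^{3/2})$ and $|p\tau(c)-p\tau(0)|\le C\sqrt c$. The same
holds on every subinterval, which proves (2).

For (3) we differentiate (\ref{Formula}):
$$
\Lambda_c'(w)=\Lambda_0'(f_{0,c}(w))W_c'-\int_0^c\dot\lambda(c-s)\frac{W_s'}{W_s^2}\,ds .
$$
As $y\to0$ the point $f_{0,c}(w)$ stays in a compact subset of $\UH$ and $W_c'\to0$. Moreover
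$-W_s'/W_s^2=yy_s^{-3}(1+O(L\sqrt s))$. The kernels $yy_s^{-3}$ are decreasing in $s$, they
concentrate at $s=0$, and their mass tends to $1/2$. This proves (3).

In case (4) the equation for $W$ gives $I_c=\frac\beta2(\beta c+iy-W_c)$. Hence
$\partial_yh_c=-\frac\beta2\re\partial_yW_c$. By (\ref{Formula}),
$$
\partial_yW_c=-\frac{ye^{I_c}}{W_c}=\frac{iy}{y_c}\Big(1+O\Big(\frac{|\beta|c}{y_c}\Big)\Big).
$$
Thus $|\partial_yh_c|\le C\beta^2y$. \qed

\begin{thebibliography}{99}

\bibitem{AM} J. Andersson and H. Mikayelyan. Regularity up to the crack-tip for the
Mumford-Shah problem. arXiv:1512.05094.

\bibitem{BC} G. I. Barenblatt and G. P. Cherepanov. On brittle cracks under longitudinal
shear. {\em J. Appl. Math. Mech.}, 25, 1961.

\bibitem{B} A. Bonnet. On the regularity of edges in image segmentation.
{\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 13:485--528, 1996.

\bibitem{BD} A. Bonnet and G. David. Cracktip is a global Mumford-Shah minimizer.
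{\em Ast\'erisque}, 274, 2001.

\bibitem{BS} G. Buttazzo and E. Stepanov. Optimal transportation networks as free Dirichlet
regions for the Monge-Kantorovich problem. {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)},
2:631--678, 2003.

\bibitem{CM} L. Carleson and N. Makarov. Laplacian path models. {\em J. Anal. Math.},
87:103--150, 2002.

\bibitem{CFM} A. Chambolle, G. A. Francfort and J.-J. Marigo. When and how do cracks
propagate? {\em J. Mech. Phys. Solids}, 57:1614--1622, 2009.

\bibitem{CLLS} A. Chambolle, J. Lamboley, A. Lemenant and E. Stepanov. Regularity for the
optimal compliance problem with length penalization. {\em SIAM J. Math. Anal.}, 49, 2017.

\bibitem{CL} A. Chambolle and A. Lemenant. The stress intensity factor for non-smooth
fractures in antiplane elasticity. {\em Calc. Var. Partial Differential Equations},
47:589--610, 2013.

\bibitem{Co} Y. Cohen et al. Where do rivers grow? Path selection and growth in a harmonic
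field. arXiv:1409.8140.

\bibitem{DT} G. Dal Maso and R. Toader. A model for the quasi-static growth of brittle
fractures: existence and approximation results. {\em Arch. Ration. Mech. Anal.},
162:101--135, 2002. The connected case is arXiv:math/0101089.

\bibitem{Dea} F. Deangelis. Solution of the Mumford-Shah conjecture. arXiv:2609.26732.

\bibitem{DFG} C. De Lellis, M. Focardi and S. Ghinassi. Endpoint regularity for $2d$
Mumford-Shah minimizers: on a theorem of Andersson and Mikayelyan.
{\em J. Math. Pures Appl.}, 155, 2021.

\bibitem{Dev} O. Devauchelle et al. Laplacian networks: growth, local symmetry and shape
optimization. arXiv:1702.04997.

\bibitem{FL} G. A. Francfort and C. J. Larsen. Existence and convergence for quasi-static
evolution in brittle fracture. {\em Comm. Pure Appl. Math.}, 56:1465--1500, 2003.

\bibitem{FM} G. A. Francfort and J.-J. Marigo. Revisiting brittle fracture as an energy
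minimization problem. {\em J. Mech. Phys. Solids}, 46:1319--1342, 1998.

\bibitem{GS} R. V. Goldstein and R. L. Salganik. Brittle fracture of solids with arbitrary
cracks. {\em Int. J. Fracture}, 10:507--523, 1974.

\bibitem{KNK} W. Kager, B. Nienhuis and L. P. Kadanoff. Exact solutions for Loewner
evolutions. {\em J. Stat. Phys.}, 115:805--822, 2004.

\bibitem{L} G. F. Lawler. {\em Conformally invariant processes in the plane}. American
Mathematical Society, 2005.

\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner. Conformal restriction: the chordal
case. {\em J. Amer. Math. Soc.}, 16:917--955, 2003.

\bibitem{N} S. B. Nadler. {\em Continuum theory. An introduction}. Marcel Dekker, 1992.

\bibitem{O1} G. E. Oleaga. The classical theory of univalent functions and quasistatic crack
propagation. {\em European J. Appl. Math.}, 17, 2006.

\bibitem{O2} G. E. Oleaga. The anti-symmetry principle for quasi-static crack propagation in
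Mode III. {\em Int. J. Fracture}, 147, 2007.

\bibitem{OA} OpenAI. Interior regularity of planar Mumford-Shah minimizers. Preprint,
github.com/openai/math, 2026.

\bibitem{P} Ch. Pommerenke. {\em Boundary behaviour of conformal maps}. Springer, 1992.

\bibitem{S} V. \v Sver\'ak. On optimal shape design. {\em J. Math. Pures Appl.},
72:537--551, 1993.

\bibitem{W} C. Wong. Smoothness of Loewner slits. {\em Trans. Amer. Math. Soc.},
366:1475--1496, 2014.

\end{thebibliography}

\end{document}
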